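# Tight mixing for the convex polygon triangulation flip walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flip walk on the triangulations of a convex $(n+2)$-gon has mixing time $\Theta(n^2)$. Its relaxation time and inverse log-Sobolev constant are also $\Theta(n^2)$. The upper bound improves the $O(n^3\log^3 n)$ bound of Eppstein and Frishberg and the $\widetilde O(n^2)$ bound of Alev, Frishberg, Sarantis, and Tetali. The lower bound improves the $\Omega(n^{3/2})$ bound of Molloy, Reed, and Steiger, and disproves Aldous's conjecture that the relaxation time is $\Theta(n^{3/2})$. For the upper bound, we use the pentagons of the associahedron to show that flips simulate rotations of the polygon cheaply. For the lower bound, we couple triangulations with complex polynomials and use one coefficient as a test function.

## 1 Introduction and background

A *triangulation* of a convex polygon is a maximal set of non-crossing diagonals. Deleting a diagonal leaves a quadrilateral, and a *flip* inserts the other diagonal of that quadrilateral. Repeated random flips give the *flip walk*, which is also the rotation walk on binary trees.

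Molloy, Reed, and Steiger [13] showed that the mixing time of this walk on the $(n+2)$-gon is polynomial and is $\Omega(n^{3/2})$. McShine and Tetali [12] proved the upper bound $O(n^5\log n)$, and Eppstein and Frishberg [8] lowered it to $O(n^3\log^3 n)$ using multicommodity flows. Alev, Frishberg, Sarantis, and Tetali [3] recently used transport flows to obtain $\widetilde O(n^2)$ for the relaxation, log-Sobolev, and mixing times. The lower bound has stayed at $n^{3/2}$, which Aldous conjectured to be the order of the relaxation time (see [2, 3]). We determine the order of all three quantities.

**Theorem 1.** *The flip walk on the triangulations of the convex $(n+2)$-gon has mixing time $\Theta(n^2)$.*

### 1.1 Rotation framework

Both bounds come from the rotational symmetry of the polygon. For the upper bound we prove a *rotation inequality*: a function that changes little under flips also changes little under rotations. Applied to sub-polygons, it lets us cut a triangulation apart and reassemble it. For the lower bound we use a holomorphic function whose energy is controlled by its degree of homogeneity, which is of order $1/n$.

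We take the central-triangle partition from [13], and the Cartesian product structure and the matchings between classes from [8]. Comparing conditional means across these matchings, and decomposing variance and entropy by the central triangle, are ideas found in [3]. We do not use the mixing bounds of those papers. Bounding an antisymmetric form through a decomposition into short cycles is the idea behind Varadhan's sector condition [18]. Our description of polynomials is that of Thurston et al. [17].

### 1.2 Paper organization

The rest of this section fixes notation and states the main results. Section 2 describes the decomposition we use, and Section 3 deduces Theorem 1 from the main results. Section 4 states the three technical tools and gives intuition for them. Appendix A proves the rotation inequality, and Appendix B proves the upper bounds. Appendices C and D prove the two lemmas behind the lower bound.

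### 1.3 The flip walk and mixing time

Put $N=n+2$. Let $\Omega_N$ be the set of triangulations of the $N$-gon, with uniform distribution $\pi$. We allow the 2-gon, which has one triangulation. Then $|\Omega_N|=C_{N-2}$, where the Catalan numbers satisfy $C_j\asymp 4^j(j+1)^{-3/2}$ and $C_{j+1}\le 4C_j$. The symbols $\lesssim$ and $\asymp$ hide absolute constants, unless a subscript shows a dependence. We identify a triangulation with its dual plane binary tree, whose leaves are the sides of the polygon.

One step of the walk stays put with probability $1/2$ and otherwise flips a uniformly random diagonal. The *mixing time* is the number of steps needed to come within total variation distance $1/4$ of $\pi$ from every start.

Write $T^e$ for $T$ with the diagonal $e$ flipped, $\|f\|^2=\mathbb E|f|^2$, and
$$\mathcal E(f)=\tfrac12\,\mathbb E\sum_{e\in T}|f(T^e)-f(T)|^2,\qquad \operatorname{Ent}h=\mathbb E\,h\log h-\mathbb Eh\log\mathbb Eh .$$
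Let $\tau_N$ be the least constant with $\operatorname{Var}f\le\tau_N\mathcal E(f)$ for all $f$. The *relaxation time*, or inverse spectral gap, of the walk is $2(N-3)\tau_N$.

### 1.4 Main results

**Theorem 2.** *We have $\tau_N\asymp N$. Thus the relaxation time of the flip walk is $\Theta(n^2)$.*

**Theorem 3.** *For every real $f$ on $\Omega_N$ and every $1\le s\le N$,*
$$\operatorname{Ent}f^2\lesssim N\mathcal E(f)\qquad\text{and}\qquad \operatorname{Ent}f^2\lesssim \frac Ns\,\mathcal E(f)+s^2\|f\|^2 .$$

The inverse log-Sobolev constant is at least the relaxation time, so it too is $\Theta(n^2)$.

## 2 Decomposing the triangulation flip graph

Let $M$ be a set of $k$ sides of the polygon, called *marks*. A triangle is *pinned* if each of its three sides is a mark or cuts off a mark. This property depends only on the triangle and on $M$.

For $k\ge3$, every triangulation has exactly $k-2$ pinned triangles. They are the branch points of the *reduced tree* spanned by the marks. Each of the $2k-3$ edges $e$ of the reduced tree corresponds to a sub-polygon, which we call a *piece*. A piece has two ends, each a mark or a side of a pinned triangle. It also has $s_e\ge0$ unmarked boundary sides, which form two possibly empty *arcs*.

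The *skeleton* $\zeta$ consists of $M$ and the pinned triangles. The triangulations with a given skeleton form the Cartesian product of the flip graphs of the pieces. There are $\prod_eC_{s_e}$ of them.

A *block* of $T$ is a sub-polygon $D$ that contains at most four pinned triangles, and each of whose sides is a boundary side or a side of a pinned triangle outside $D$. Let $f_D$ be the average of $f$ over all retriangulations of $D$. Throughout, we put
$$\kappa=\kappa_N=\max_{4\le N'\le N}\tau_{N'}/N'\ \ge\ 1/8.$$

**Lemma 4.** *Fix $M$, and let $g-1$ be the length of the longest run of unmarked sides. Then*
$$\|f-\mathbb E[f\mid\zeta]\|^2+\mathbb E\sum_{D\text{ block}}|f-f_D|^2\lesssim\kappa g\,\mathcal E(f).$$

*Proof.* Pieces and blocks have $O(g)$ sides. The first term is bounded by tensorizing variance over the pieces. For the second term, a block remains a block when it is retriangulated, because the total number of pinned triangles is fixed. So we may apply the definition of $\kappa$ inside $D$, conditionally on the outside. Each diagonal lies in $O(1)$ blocks. ∎

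We will choose $M$ independently of $T$, either as a uniform $k$-set or by marking each side with probability $k/N$. In both cases a union bound gives $\mathbb Eg\lesssim N(\log k)/k$.

## 3 Bounding mixing via entropy

*Proof of Theorem 1 from Theorems 2 and 3.* The mixing time is at least $\log 2$ times the relaxation time minus one [11, Chapter 12]. This gives the lower bound.

For the upper bound, let $h$ be the density of the walk at some step, and let $x=\operatorname{Ent}h\le N\log4$. When $x$ is large, use the second inequality of Theorem 3 with $s$ a small multiple of $\sqrt x$. Otherwise use the first. We get $\mathcal E(\sqrt h)\gtrsim\max(x,x^{3/2})/N$.

The density after one more step is the average over $e$ of $(h(T)+h(T^e))/2$. The convex function $\varphi(y)=y\log y$ satisfies
$$\varphi\Big(\frac{y+z}2\Big)\le\frac{\varphi(y)+\varphi(z)}2-\frac{(\sqrt y-\sqrt z)^2}8 .$$
So one step lowers the entropy by $\gtrsim\max(x,x^{3/2})/N^2$. Halving an entropy $x\ge1$ therefore takes $O(N^2/\sqrt x)$ steps. These times form a geometric series, and the entropy falls below $1/8$ in $O(N^2)$ steps. Pinsker's inequality finishes the proof. ∎

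## 4 The framework

### 4.1 Simulating rotations by flips

Let $\rho$ rotate a triangulation by one side, and put $\eta=0.004$. The following theorem is proved in Appendix A.

**Theorem 5 (rotation inequality).** *If $f\circ\rho=e^{\mathrm i\theta}f$ with $0<|\theta|\le\pi$, then*
$$\|f\|^2\lesssim(|\theta|^{-1}+\kappa N^{1-\eta})\,\mathcal E(f).$$
*Consequently, for every $f$ and every integer $j$,*
$$\|f\circ\rho^j-f\|^2\lesssim(|j|+\kappa N^{1-\eta})\,\mathcal E(f).$$

The unknown $\kappa$ appears only in a lower-order term. In Appendix B this lets us solve for $\kappa$.

### 4.2 A slowly varying function

Identify an edge $Q$ of the flip graph with a dissection into one quadrilateral and triangles. Orient it by a rule that depends only on the quadrilateral, and let $\nabla f(Q)$ be the increment of $f$ along it. Write $\langle\psi\rangle=|\Omega_N|^{-1}\sum_Q\psi(Q)$, so that $\mathcal E(f)=\langle|\nabla f|^2\rangle$. Let $R_L(Q)$ be the number of vertices within graph distance $L$ of the quadrilateral.

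**Lemma 6.** *There are constants $L,p$ such that, for all large $N$, some real function $f$ on $\Omega_N$ satisfies*
$$\operatorname{Var}f\gtrsim1,\qquad\mathcal E(f)=o(1),\qquad\langle R_L^{-p}|\nabla f|^2\rangle\lesssim1/N .$$

The weight $R_L^{-p}$ discounts flips near vertices of high degree. We remove it by running the walk for a short time. Let $\mathsf P_t$ be the semigroup in which each diagonal flips at rate one.

**Lemma 7.** *There is a constant $t_0>0$ such that $\langle R_L^{p}|\nabla\mathsf P_{t_0}u|^2\rangle\lesssim_{L,p}\mathcal E(u)$ for all $u$, $L$, and $p$.*

These lemmas are proved in Appendices C and D.

*Proof of the lower bound in Theorem 2.* Take $f$ from Lemma 6 and put $u=\mathsf P_{t_0}f$. By reversibility and Cauchy–Schwarz,
$$\mathcal E(u)=\langle\nabla f\cdot\nabla\mathsf P_{t_0}u\rangle\lesssim N^{-1/2}\mathcal E(u)^{1/2}.$$
Hence $\mathcal E(u)\lesssim1/N$. Also $\operatorname{Var}u\ge\operatorname{Var}f-2t_0\mathcal E(f)\gtrsim1$. ∎

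### 4.3 Intuition for the exponent

The pentagons of the flip graph have a natural orientation. Their boundaries add up to a flow in which every leaf slides around the tree, and this flow rotates the labels. Under a complex function $f$, the total signed area of the pentagons is $O(\mathcal E(f))$. If $f$ gains a phase $\theta$ under rotation, we therefore expect $\mathcal E(f)\gtrsim|\theta|\,\|f\|^2$. The smallest nonzero phase is $2\pi/N$.

Area and energy agree for holomorphic maps, so these should be the extremal functions. A tree describes how the sheets of a polynomial of degree $d=N-1$ are glued, and a flip corresponds to moving a few critical values. The coefficient of $z^{d-2}$ is holomorphic in the critical values and homogeneous of degree $2/d$. This forces its energy to be $O(1/d)$ times its mean square.

# Appendix

## A Proof of the rotation inequality

Let $\mathbf e$ be a normalized Brownian excursion. In the real tree that it encodes, the root and $N-1$ independent uniform times span a uniform plane binary tree with $N$ leaves [1, 10]. We realize $T$ in this way, with side $1$ as the root. We will bound $\mathbb E[f\mid\mathbf e]$ and $f-\mathbb E[f\mid\mathbf e]$ separately.

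### A.1 Summing over pentagons

**Lemma 8.** *If $f\circ\rho=e^{\mathrm i\theta}f$, then $|\sin\theta|\,\|\mathbb E[f\mid\mathbf e]\|^2\lesssim\mathcal E(f)$.*

*Proof.* Let $U$ be uniform in $\Omega_{2N}$. Color a uniformly random half of its leaves red and the rest blue. Let $U_r$ and $U_b$ be the trees spanned by the two colors, with leaves relabeled $1,\dots,N$ in order. Put $F=f(U_r)$ and $G=\overline{f(U_b)}$.

The flips of $U$ that change $U_r$ induce distinct flips of $U_r$. When rooted at a random leaf, $U_r$ is uniform, by the sampling description above. Also $\sum_e|f(T^e)-f(T)|^2$ is invariant under rotation. Hence $\mathcal E(F)$ and $\mathcal E(G)$, averaged over colorings, are at most $\mathcal E(f)$.

For a directed flip put
$$\alpha(U,U')=\tfrac12\big(G(U)+G(U')\big)\big(F(U')-F(U)\big).$$
Let $\sigma$ be a side of the flipped quadrilateral. Call the flip *forward at $\sigma$* if it moves the apex of the triangle on $\sigma$ counterclockwise. Each direction of a flip is forward at exactly two of the four sides. Since $\alpha$ is antisymmetric, its sum over all pairs (side, forward flip) is zero.

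Consider first the pairs in which $\sigma$ is a diagonal. Adding the triangle beyond $\sigma$ to the quadrilateral gives a pentagon. By rotational symmetry, the five forward flips in a pentagon form a directed 5-cycle. The sum of $\alpha$ around a cycle does not change when a constant is added to $G$. So it is $\lesssim\sum(|\nabla F|^2+|\nabla G|^2)$, summed over the cycle. Each flip lies on at most four such cycles. After dividing by $|\Omega_{2N}|$ and averaging over colorings, these pairs contribute $O(\mathcal E(f))$.

Now let $\sigma$ be the leaf $i$. The flip does not change the tree spanned by the other leaves. So $\alpha=0$ if $i$ is blue, and $\alpha$ is the increment of $FG$ if $i$ is red. The forward flips at $i$ form paths. These start at the trees in which $i,i+1$ are siblings and end at the trees in which $i-1,i$ are siblings. Telescoping gives
$$\Big|\sum_{i=1}^{2N}\mathbb E\big[FG\,\mathbf 1_{i,i+1\text{ siblings}}\,(\mathbf 1_{i\text{ red}}-\mathbf 1_{i+1\text{ red}})\big]\Big|\lesssim\mathcal E(f).$$

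For $i<2N$, exchanging the colors of the two siblings changes neither $F$ nor $G$, so the term vanishes. For $i=2N$, each of the two mixed colorings of a sibling pair $(2N,1)$ has the same probability $q\ge1/16$. Contract this pair to a single root leaf. The red and blue trees $T_r,T_b$ with this common root are distributed as two independent samples from one excursion. The color of leaf $1$ labels the root $1$, and the other color labels it $N$. Up to sign, the remaining term is
$$q\,\mathbb E\big[f(\rho T_r)\overline{f(T_b)}-f(T_r)\overline{f(\rho T_b)}\big]=2\mathrm iq\sin\theta\,\|\mathbb E[f\mid\mathbf e]\|^2 .\qquad∎$$

### A.2 Moving a vertex a short distance

Put $r_0=N^{0.52}$. Lemmas 9 and 10 are trivial for bounded $N$, so we assume that $N$ is large.

**Lemma 9.** *In a polygon with vertices $0,\dots,m$, where $m<N$, let $A$ be the apex of the triangle on the side $(0,m)$. Then*
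$$\sum_{r\le r_0}\Pr(A=r)\,\big|\mathbb E[f\mid A=r]-\mathbb Ef\big|^2\lesssim\kappa N^{0.7}\mathcal E(f).$$

*Proof.* Let $w=\lceil N^{2/3}\rceil$. If $m\le4w$, bound the left side by $\operatorname{Var}f$. Otherwise mark the sides $(0,m)$, $(w-1,w)$, and $(m-w,m-w+1)$. The pinned triangle is $(a,x,m-b)$, with $0\le a,b<w$. Summing the Catalan estimate over $x$ gives
$$\Pr(a,b)\lesssim(a+b+1)^{-3/2}\big((w-a)^{-1/2}+(w-b)^{-1/2}\big).$$
So $\sigma=(a+1)^{-1/2}+(b+1)^{-1/2}$ has $\mathbb E\sigma\lesssim w^{-1/2}\log w$. The same bound holds given $A=r\le r_0$, by the same calculation in the polygon $r,\dots,m$.

Put $p_m(r)=\Pr(A=r)=C_{r-1}C_{m-r-1}/C_{m-1}$ and $p(r)=4^{-r}C_{r-1}$. Then $p_m(r)\lesssim r^{-3/2}+(m-r)^{-3/2}$. For $r\le m/2$ we also have $p(r)\le p_m(r)=p(r)(1+O(r/m))$.

Let $\mathcal G$ record everything outside the piece containing $(0,m)$. For $r\le r_0$,
$$h_r:=\Pr(A=r\mid\mathcal G)=\mathbf 1_{r\le a}\,p_{a+b+1}(r).$$
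Splitting the sum at $r=a/2$ shows that $\sum_{r\le r_0}|h_r-p(r)|\lesssim\sigma$. For $g=g(A)$ supported on $A\le r_0$, Cauchy–Schwarz now gives
$$\operatorname{Var}\mathbb E[g\mid\mathcal G]\le\mathbb E\Big|\sum_rg(r)(h_r-p(r))\Big|^2\lesssim\sum_r|g(r)|^2\,\mathbb E[(h_r+p(r))\sigma]\lesssim\frac{\log w}{\sqrt w}\|g\|^2 .$$
Here we used $\mathbb E[h_r\sigma]=p_m(r)\mathbb E[\sigma\mid A=r]$.

Finally, $\|f-\mathbb E[f\mid\mathcal G]\|^2\lesssim\kappa w\mathcal E(f)$ and $\operatorname{Var}f\le\kappa N\mathcal E(f)$. Therefore
$$|\operatorname{Cov}(f,g)|^2\lesssim\kappa\,(w+Nw^{-1/2}\log w)\,\mathcal E(f)\|g\|^2 ,$$
and the lemma follows by duality. ∎

### A.3 Resampling the leaves

**Lemma 10.** *For every $f$,*
$$\|f\circ\rho-f\|^2+\|f-\mathbb E[f\mid\mathbf e]\|^2\lesssim\kappa N^{1-\eta}\mathcal E(f).$$

*Proof.* Assume $\mathbb Ef=0$. Choose $k=\lceil N^{0.005}\rceil$ marks uniformly, and put $G(\zeta)=\mathbb E[f\mid\zeta]$. By Lemma 4, $\|f-G\|^2\lesssim\kappa N^{1-\eta}\mathcal E(f)$.

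*Steps and chains.* Around the polygon, the $4k-6$ arcs are separated by *dividers*, namely the marks and the corners of the pinned triangles. An *$r$-step* $\zeta\to\zeta'$ moves one divider $r$ places into an adjacent arc of length at least $r$.

Write $\Pr(\zeta)=\mathcal Z^{-1}\prod_eC_{s_e}$. Let the weight $W$ of a step be the same expression with the $r$ transferred sides omitted. Then
$$WC_{r-1}\gtrsim r^{-3/2}\max(\Pr(\zeta),\Pr(\zeta')).$$

Moving a mark does not change $G$. Suppose the step changes a pinned triangle $xyz$ to $x'yz$, where $x'$ lies in the piece on $xy$. Flipping $xy$ matches the triangulations in $\zeta$ that contain $xx'y$ with those in $\zeta'$ that contain $xx'z$. Both sets have probability $WC_{r-1}$. Compare the mean of $f$ on each set with the corresponding value of $G$ by Lemma 9, applied in the relevant piece. Compare the two means with each other across the matching. Each piece and each flip is used $O(1)$ times, so
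$$\sum_{r\le r_0}\ \sum_{r\text{-steps}}WC_{r-1}|G(\zeta)-G(\zeta')|^2\lesssim\kappa N^{0.7}\mathcal E(f).$$

An *$r$-chain* passes $r$ sides from arc to arc through at most $4k-6$ consecutive dividers. All of its steps have the same weight, and each step lies in $O(k^2)$ chains. By Cauchy–Schwarz,
$$\sum_{r\le r_0}r^{-3/2}\sum_{r\text{-chains }\zeta\to\zeta'}(\Pr(\zeta)+\Pr(\zeta'))\,|G(\zeta)-G(\zeta')|^2\lesssim k^3\kappa N^{0.7}\mathcal E(f).\tag{1}$$
Rotation by one side is a $1$-chain through all the dividers. This proves the bound on $\|f\circ\rho-f\|^2$.

*Resampling.* Let $\mathcal F$ record $\mathbf e$ and the times of the marks. The dividers then cut $[0,1]$ into $O(k)$ intervals, of lengths $p_i$. The unmarked times are independent and uniform, and $\zeta$ is determined by the number that fall in each interval.

Let $\Pi_{ij}$ average over resampling each time that lies in interval $i$ or $j$, uniformly within their union. We claim that
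$$\mathbb E\operatorname{Var}(G\mid\mathcal F)\le\sum_{i<j}\|G-\Pi_{ij}G\|^2 .$$
For a function $\phi$ of the interval of a single time, this is the inequality $\operatorname{Var}\phi\le\sum_{i<j}\frac{p_ip_j}{p_i+p_j}|\phi_i-\phi_j|^2$. In general, decompose $G$ into martingale increments by revealing the times one at a time. Each increment space is invariant under $\Pi_{ij}$. On it, $1-\Pi_{ij}$ dominates the corresponding operator for the newly revealed time. This proves the claim.

The resampling behind $\Pi_{ij}$ changes $\zeta$ by an $r$-chain, where $r$ is the difference of two conditionally independent binomial variables. Of two binomial values at distance $r$, the less likely has probability at most
$$\beta(r)=\min\big(1/r,\ e^{-r^2/2N}\big),$$
by unimodality and Hoeffding's inequality. So the pair $(\zeta,\zeta')$ has probability at most $\beta(r)(\Pr(\zeta)+\Pr(\zeta'))$.

The terms with $r>r_0$ contribute $O(N^{-10})\operatorname{Var}f$. For $r\le r_0$ we have $\beta(r)\le\sqrt{r_0}\,r^{-3/2}$, so (1) gives
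$$\mathbb E\operatorname{Var}(G\mid\mathcal F)\lesssim k^5\sqrt{r_0}\,\kappa N^{0.7}\mathcal E(f)\lesssim\kappa N^{0.985}\mathcal E(f).$$
Thus $\mathbb E\operatorname{Var}(f\mid\mathcal F)\lesssim\kappa N^{1-\eta}\mathcal E(f)$.

Given $\mathbf e$, the value $f(T)$ is a symmetric function of $N-1$ independent times. By the Hoeffding decomposition, any $k$ of them explain at most a fraction $k/(N-1)$ of its variance. Hence $\mathbb E\operatorname{Var}(f\mid\mathbf e)\le2\,\mathbb E\operatorname{Var}(f\mid\mathcal F)$. ∎

*Proof of Theorem 5.* For $|\theta|\le\pi/2$, combine Lemma 8 with the bound on $f-\mathbb E[f\mid\mathbf e]$. For $|\theta|>\pi/2$, use $\|f\|\le\|f\circ\rho-f\|$ and Lemma 10. For the last statement, split $f$ into eigenfunctions of $\rho$. These are orthogonal for both $\|\cdot\|^2$ and $\mathcal E$, and $|e^{\mathrm ij\theta}-1|^2\lesssim\min(|j\theta|,1)$. ∎

## B Tight mixing for triangulations: upper bound

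### B.1 Relaxation time

We need a known type of spectral gap bound for Kac-like walks (see [5]). We include a proof by a coupling in the style of Oliveira [14].

**Lemma 11.** *Let $s\in\mathbb N^m$ have a fixed sum and law proportional to $\prod_i\binom{2s_i}{s_i}$. Let $\operatorname{Var}_{ij}$ denote variance given all coordinates other than $i,j$. Then*
$$\operatorname{Var}H\le\frac8{m-1}\sum_{i<j}\mathbb E\operatorname{Var}_{ij}H .$$

*Proof.* The vector $s$ is multinomial with a $\mathrm{Dirichlet}(\frac12,\dots,\frac12)$ parameter $p$. Consider the processes that resample each pair of coordinates of $s$, or of $p$, at rate one. The map $H\mapsto\mathbb E[H\mid p]$ is an injection into polynomials and intertwines the two generators.

Run two copies of the process for $p$, using the same $\mathrm{Beta}(\frac12,\frac12)$ splitting variables, and let $y$ be their difference. Updating $i,j$ changes $|y|^2$ by $\frac34(y_i+y_j)^2-y_i^2-y_j^2$ on average. Since $\sum y_i=0$, the sum over pairs is at most $-\frac{m-1}4|y|^2$. So Lipschitz constants decay at rate at least $(m-1)/8$, and therefore so does every nonconstant polynomial eigenfunction. ∎

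*Proof of the upper bound in Theorem 2.* Suppose $\kappa_N$ is unbounded. Then there are arbitrarily large $N$ with $\tau_N=\kappa N$ and with $\kappa$ arbitrarily large. Choose a nonconstant $f$ with $\operatorname{Var}f=\kappa N\mathcal E(f)$ that is also an eigenfunction of $\rho$. If its phase is nonzero, Theorem 5 gives $\kappa\lesssim1+\kappa N^{-\eta}$, a contradiction. So $f$ is invariant under rotation.

Fix a large constant $k$, choose $k$ marks uniformly, and put
$$G=\mathbb E[f\mid\zeta],\qquad A=\kappa N\,\frac{\log k}{k}\,\mathcal E(f),\qquad B=(N+\kappa N^{1-\eta})\,\mathcal E(f).$$
By Lemma 4, $\|f-G\|^2\lesssim A$.

Name the pieces $1,\dots,2k-3$ in random order. Up to rotation, the skeleton is described by three things: the reduced plane tree $\beta$ with named edges, the size vector $s$, and the split of each $s_e$ between two arcs. The tree $\beta$ is uniform and independent of $s$. The law of $s$ is proportional to $\prod(s_e+1)C_{s_e}$, which is the law in Lemma 11. Given $\beta$ and $s$, the splits are independent and uniform.

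*Regrafting.* Cut the polygon along a side $\sigma$ of a pinned triangle. Glue the part containing that triangle onto a mark of the other part, and mark the exposed copy of $\sigma$ instead. Call this a *regraft*. It preserves the measure and every piece. In $\beta$, it detaches the subtree at the end of an edge and attaches it at a leaf.

A regraft is a rotation of the other part, by an amount that does not depend on that part's triangulation. By Theorem 5 and Jensen's inequality, the mean square changes of $G$ under all regrafts sum to $O_k(B)$.

One regraft makes any given edge a leaf edge. The split of a leaf edge does not affect $G$, because changing it only moves a mark. Tensorizing over the splits gives $\|G-\mathbb E[G\mid\beta,s]\|^2\lesssim_kB$. Let $[\beta]$ be the class of named trees reachable from $\beta$ by regrafts, and put $H=\mathbb E[G\mid[\beta],s]$. There are $O_k(1)$ named trees, so
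$$\|G-H\|^2\lesssim_kB .$$

*The classes.* A *cherry* is a node with two leaf edges. Root a tree at a leaf. Repeatedly moving cherries to the leftmost leaf turns it into a comb, so every class contains every shape.

At a cherry, regrafting the rest of the tree onto one of the two leaves cyclically permutes the three names there. The same permutation is available at any node: move two of its subtrees away, permute, and move them back. These 3-cycles generate the alternating group on the names.

It follows that renaming acts transitively on the classes, so $\mathbb E[H\mid[\beta]]$ is constant. It also follows that, within a class, every triple of names is equally likely to meet at a cherry. The expected number of cherries is $kC_{k-3}/C_{k-2}\ge k/4$.

*The sizes.* For a cherry $u$, let $\operatorname{Var}_u$ be variance given $\beta$ and the sizes and splits of all pieces not at $u$. Lemma 11, applied within each class, gives
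$$\operatorname{Var}H\lesssim\mathbb E\sum_u\operatorname{Var}_uH\le2\,\mathbb E\sum_u\operatorname{Var}_uG+O_k(B).$$
The triangle $u$ and its three pieces form a block $D$. The function $\mathbb E[f_D\mid\zeta]$ depends only on the data that $\operatorname{Var}_u$ fixes. So Lemma 4 bounds the last sum by $O(A)$.

Altogether $\operatorname{Var}f\le O(A)+O_k(B)$. In other words,
$$\kappa\le O\Big(\frac{\log k}k\Big)\kappa+O_k(1+\kappa N^{-\eta}).$$
Taking first $k$ and then $N$ large gives a contradiction. ∎

### B.2 Eliminating the logarithms

From now on $\kappa=O(1)$. Let $\Delta$ be the triangle containing the slightly perturbed center of the regular polygon. It cuts off polygons $A_1,A_2,A_3$, each with at most $N/2+1$ sides. Write $|A|$ for the number of sides of $A$.

**Lemma 12.** *There is a constant $\gamma>0$ such that every event $E$ determined by $\Delta$ with $\pi(E)\le\delta\le1$ satisfies*
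$$\mathbb E[f^2;E]\lesssim\delta^\gamma\big(N\mathcal E(f)+\|f\|^2\big).$$

*Proof.* Every value of $\Delta$ has probability $\gtrsim N^{-3}$. So we may assume that $\delta\gtrsim N^{-3}$ and that $\delta$ is small. Put $k=\delta^{-1/20}$ and $\varepsilon=k^{-2}$, and mark each side with probability $k/N$.

Remove from $A_i$ the triangles pinned by the marks of $A_i$ alone. Let $D_i$ be the remaining cell that borders $\Delta$. Adding one mark pins at most one new triangle, so $D=\Delta\cup D_1\cup D_2\cup D_3$ is a block. Call the outcome *good* if $|D_i|\ge\varepsilon|A_i|$ for all $i$.

Fix a block $D$ and a triangle in it that satisfies these three inequalities. Under retriangulation of $D$, this triangle has probability $\asymp(|D|/\prod|D_i|)^{3/2}$. This is $O(\varepsilon^{-9/2})$ times its unconditional probability. Use $f^2\le2(f-f_D)^2+2f_D^2$ and sum over the $O(|M|+1)$ blocks. Lemma 4 gives
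$$\mathbb E[f^2;E,\text{ good}]\lesssim\frac{\log k}k N\mathcal E(f)+k\varepsilon^{-9/2}\delta\,\|f\|^2 .$$

For the bad outcomes, condition on everything outside $A_i$. Let $b$ be the probability over the marks that $|D_i|<\varepsilon|A_i|$, as a function of the triangulation of $A_i$. For any set $M'$ of marks on $A_i$, at most a fraction $(2|M'|+1)\varepsilon$ of the sides lie in cells this small. So the average of $b$ over each rotation orbit of $A_i$ is $O(k\varepsilon)=O(1/k)$.

Let $J=\lceil|A_i|/\sqrt k\rceil$, and let $\rho$ now rotate $A_i$. The average of $b$ over any $J$ consecutive rotations is $O(k^{-1/2})$. Average the inequality $f^2\le2(f-f\circ\rho^j)^2+2(f\circ\rho^j)^2$ over $0\le j<J$, and apply Theorem 5. This gives
$$\mathbb E[bf^2]\lesssim(k^{-1/2}+N^{-\eta})N\mathcal E(f)+k^{-1/2}\|f\|^2 .$$
In both displays, every coefficient is bounded by a constant times a positive power of $\delta$. ∎

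*Proof of Theorem 3.* Let $\|f\|=1$ and $h=\mathbb E[f^2\mid\Delta]$. Since $\pi(h>e^u)\le e^{-u}$, Lemma 12 gives, for every $u_0\ge0$,
$$\operatorname{Ent}h\le\int_0^\infty\mathbb E[h;h>e^u]\,du\le u_0+O(e^{-\gamma u_0})(N\mathcal E(f)+1).$$
Hence, for every $f$ and every $0<\varepsilon\le1$,
$$\operatorname{Ent}f^2\le\mathbb E\operatorname{Ent}(f^2\mid\Delta)+\varepsilon N\mathcal E(f)+O(\log(2/\varepsilon))\|f\|^2 .\tag{2}$$
The first term on the right tensorizes over $A_1,A_2,A_3$.

Let $\ell_N$ be the best constant in $\operatorname{Ent}f^2\le\ell_N\mathcal E(f)$ over polygons with at most $N$ sides. Rothaus's lemma [15] states that $\operatorname{Ent}f^2\le\operatorname{Ent}(f-\mathbb Ef)^2+2\operatorname{Var}f$. Combined with (2) at $\varepsilon=1$ and Theorem 2, it gives $\ell_N\le\ell_{\lfloor N/2\rfloor+1}+O(N)$. So $\ell_N\lesssim N$.

Now let $2^j\le s<2^{j+1}$. Apply (2) with $\varepsilon=2^{-j}$ for $j$ levels of recursion. Then apply $\ell_{N'}\lesssim N'$ to the remaining polygons, which have $O(2^{-j}N)$ sides. Polygons on one level have disjoint sets of diagonals, and (2) is used at most $3^j$ times. The result is
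$$\operatorname{Ent}f^2\lesssim2^{-j}N\mathcal E(f)+(j+1)3^j\|f\|^2,$$
and $(j+1)3^j\lesssim s^2$. ∎

## C Tight mixing for triangulations: lower bound

In this section we prove Lemma 6. Put $d=N-1$.

### C.1 Polynomials and portraits

A *portrait* is a family of disjoint, non-crossing finite sets $B_1,\dots,B_m$ on the circle $\mathbb R/d\mathbb Z$, called *classes*, with two properties:

- The points of $B_i$ are all congruent modulo one to an *angle* $\theta_i$.
- The *multiplicities* $k_i=|B_i|-1\ge1$ sum to $d-1$.

A class of multiplicity one is a *chord*. The convex hulls of the classes cut the disc into $d$ *faces*, each of which meets the circle in total length one.

We use the following form of the Riemann existence theorem [17, Section 3], where portraits are called primitive majors. Given a portrait and real *heights* $h_i$, there is a unique polynomial
$$P(z)=z^d+d\,a\,z^{d-2}+\cdots$$
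with critical points $c_i$ of multiplicities $k_i$ such that:

- $P(c_i)=v_i=e^{w_i}$, where $w_i=h_i+2\pi\mathrm i\theta_i$.
- The lifts at $c_i$ of the outward ray from $v_i$ tend to infinity in the directions $e^{2\pi\mathrm ix/d}$, for $x\in B_i$.

Every polynomial of this form whose critical points have nonzero values with distinct arguments arises in this way.

The polynomial depends continuously on the data, also when two classes of equal height touch and merge. Indeed, polynomials of this form with bounded critical values form a compact set, and the limiting data determine the monodromy of any limit.

Our test function is built from the coefficient $a$. The inverse of $P^{1/d}=z+a/z+\cdots$ is univalent outside the circle of radius $e^{\max h_i/d}$. So the area theorem gives
$$|a|\le e^{2\max h_i/d}.\tag{3}$$

Fix $k_1,\dots,k_m$. The tuples $(P,c_1,\dots,c_m)$ with $P'=d\prod(z-c_i)^{k_i}$ and $\sum k_ic_i=0$ form a space isomorphic to $\mathbb C^m$. The map to $(v_1,\dots,v_m)$ is the Lyashko–Looijenga map [9, Chapter 5]. It is finite, because it is weighted homogeneous and only $z^d$ maps to zero. It is locally invertible where the $c_i$ are distinct: a tangent vector in its kernel is a polynomial of degree at most $d-2$ that vanishes to order $k_i$ at each $c_i$. Thus $a$ is locally a holomorphic function of the $w_i$ there.

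### C.2 Coupling with triangulations

Label the vertices $0,\dots,d$. Let $\xi_j$ count the triangles of $T$ whose smallest vertex is $j$, and put $Z_j=1-j+\sum_{i<j}\xi_i$. This is the Łukasiewicz bijection between $\Omega_N$ and the vectors $(\xi_0,\dots,\xi_{d-1})$ with sum $d-1$ and with $Z_j\ge1$ for $j<d$. It has two properties that we need.

- The edges from $j$ to larger vertices lead to the first times after $j$ at which $Z$ equals $Z_{j+1},Z_{j+1}-1,\dots,Z_j-1$.
- A flip in a quadrilateral whose two smallest vertices are $j<l$ moves one unit between $\xi_j$ and $\xi_l$.

A *configuration* $\omega$ is a finite set of *atoms*, each with a position $t_i\in(0,d)$, a multiplicity $k_i\ge1$, and a height $h_i\in\{0,1\}$. Put $Z_\omega(t)=1-t+\sum_{t_i\le t}k_i$. Call $\omega$ *admissible* if $\sum k_i=d-1$ and $Z_\omega>0$ on $[0,d)$.

Up to null sets, admissible configurations correspond bijectively to portraits with heights in $\{0,1\}$. The class of an atom consists of $t_i$ and the first later times at which $Z_\omega$ has fallen by $1,\dots,k_i$. Conversely, $t_i=\min B_i$. These maps are inverse because an arc of length $\ell$ between consecutive points of a class contains classes of total multiplicity $\ell-1$. This is a continuous form of Stanley's parking function bijection [16].

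Give configurations independent fair heights and the measure
$$\mu=\sum_m\frac1{m!}\sum_{k_1,\dots,k_m}\prod_{i=1}^m\frac{dt_i}{k_i}.$$
Let $\xi_j(\omega)$ be the total multiplicity in $I_j=(j,j+1)$. Since $\exp\sum_kx^k/k=1/(1-x)$, every vector $\xi$ has $\mu$-measure exactly one. So $\mu$, normalized on admissible configurations, projects to the uniform distribution on $\Omega_N$. Define
$$f(T)=\mathbb E[a\mid T].$$

We use two further descriptions of $\mu$.

- On portraits, it is Lebesgue measure on the angles, times counting measure on the portraits with those angles, times $\prod1/k_i$. So it is invariant under rotation, and $\mathbb Ea=0$.
- Given $\xi$, the intervals $I_j$ are independent Blackwell–MacQueen urns [4]. To pass from $r$ to $r+1$ points in $I_j$, copy a uniformly chosen existing point with probability $r/(r+1)$. Otherwise add a point with uniform position and fair height.

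### C.3 Energy and size of the coefficient

For a class $i$, keep the other critical values fixed and put
$$\mathcal D_i=\int_{-\infty}^1|\partial a/\partial w_i|^2\,dh_i .$$
Switching $h_i$ between $0$ and $1$ changes $a$ by at most $\sqrt{\mathcal D_i}$.

**Lemma 13.** $\mathbb E\sum_i\mathcal D_i\lesssim1/d$.

*Proof.* Fix the multiplicities. Let $\Phi(v)$ be the sum of $|a|^2$ over the fiber above $v\in\mathbb C^m$, counted with multiplicity. Since the map is finite, $\Phi$ is continuous and plurisubharmonic. Its average $F(h_1,\dots,h_m)$ over the angles is therefore convex, and nondecreasing in each coordinate.

Replacing $P(z)$ by $\lambda^dP(z/\lambda)$ multiplies $v$ by $\lambda^d$ and $a$ by $\lambda^2$. Hence $F(h+t\mathbf 1)=e^{4t/d}F(h)$. Every subgradient of $F$ thus has coordinate sum $4F/d$. So the left partial derivatives of $F$ are nonnegative and sum to at most $4F/d$.

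The Laplacian of $|a|^2$ in $w_i$ is $4|\partial a/\partial w_i|^2$. Integrate it over $h_i<1$ and over the angles. This shows that, at $h_i=1$, the $i$th left derivative of $F$ is at least four times the angular average of the fiber sum of $\mathcal D_i$.

Each height equals $1$ with probability $1/2$. Averaging over heights and multiplicities gives $\mathbb E\sum_i\mathcal D_i\le(2/d)\,\mathbb E|a|^2$. Now apply (3). ∎

**Lemma 14.** $\mathbb E|a|^2\gtrsim1$.

*Proof.* Call a chord of height $1$, together with one of its two arcs, *balanced* if that arc has length $\ell\in[d/3,2d/3]$. Let $u$ be the midpoint of the arc. Fix the other critical values, and let the chord's value $v_i$ range over $|v_i|>e$.

No other critical value meets the outward ray from $v_i$. So $\ell$ is locally constant, and
$$\Psi=a\exp\big(-2(h_i+2\pi\mathrm iu)/d\big)$$
is locally holomorphic. It is bounded by (3).

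As $v_i\to\infty$, the correspondingly rescaled polynomial has all its other critical values tending to zero. It converges to $(z-z_1)^\ell(z-z_2)^{d-\ell}$, with real roots and a critical value of modulus one. This forces $|z_1-z_2|\ge1$. Hence
$$\Psi\to-\frac{\ell(d-\ell)(z_1-z_2)^2}{2d^2}\le-\frac19 .$$
The sum of $\Psi$ over the balanced choices in the fiber is a bounded holomorphic function of $v_i$. So its mean on $|v_i|=e$ equals its limit at infinity. If $K$ counts the balanced choices in a configuration, it follows that $\mathbb E[|a|K]\ge\mathbb EK/9$.

Cutting along a chord splits a portrait into portraits on circles of lengths $\ell$ and $d-\ell$. These have total measures $C_{\ell-1}$ and $C_{d-\ell-1}$. Therefore
$$\mathbb EK\asymp\sum_\ell d\,\frac{C_{\ell-1}C_{d-\ell-1}}{C_{d-1}}\asymp\sqrt d .$$
Two balanced chords split the circle into lengths $\ell_1,\ell_3\ge d/3$ and a middle length $\ell_2$. Their positions have measure $O(d\ell_2)$. So
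$$\mathbb EK^2\lesssim\sqrt d+\sum_{\ell_1,\ell_2}d\ell_2\,\frac{C_{\ell_1-1}C_{\ell_2-1}C_{\ell_3-1}}{C_{d-1}}\lesssim d .$$
Cauchy–Schwarz finishes the proof. ∎

### C.4 The effect of one flip

An *instance* is a triple $(\xi,j,l)$ such that $T=\xi+e_j$ and $T'=\xi+e_l$ encode triangulations, where $e_j$ denotes a unit vector. We require that either $j=l$, or $T$ and $T'$ differ by a flip whose two smallest vertices are $j<l$.

Sample $\omega$ from $\mu$ with counts $\xi$. Obtain $X$ and $X'$ from $\omega$ by independent urn steps in $I_j$ and $I_l$. Then
$$f(T)-f(T')=\mathbb E[a(X)-a(X')].$$

Let $L$ be a large absolute constant, and let $R$ count the vertices within distance $L$ of $j$ in $T$. Call a time $t$, or an atom at $t$, *near* if the vertex $\lfloor t\rfloor$ is within distance $L-1$ of $j$. The near atoms have total multiplicity $O(R)$. Let $\delta$ be the least distance modulo one between two near atoms of $\omega$, or $1/2$ if there are fewer than two. The angles are independent and uniform, so $\mathbb E\log^2(2/\delta)\le R^{O(1)}$.

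**Lemma 15.** *There are quantities $S=S(\omega,j,l)\ge0$ and a constant $p$ such that*
$$\mathbb E\big[|a(X)-a(X')|^2\mid\omega\big]\le R^{O(1)}\log^2(2/\delta)\,S,\qquad\frac1{|\Omega_N|}\sum_{\text{instances}}R^{-p}\,\mathbb ES\lesssim\frac1d .$$

*Proof.* **Moving a point.** Let $d'$ be the first zero of $Z_\omega$. The atoms of $\omega$ before $d'$ define a portrait on $\mathbb R/d'\mathbb Z$. For $t\in(0,d')$, adding an atom of multiplicity one at $t$ gives an admissible configuration $\omega+t$. Its new chord joins $t$ to the first later time at which $Z_\omega=Z_\omega(t)-1$. The limits at $t=0$ and $t=d'$ agree, so we regard $t$ as a point of $\mathbb R/d'\mathbb Z$.

As $t$ increases, the chord turns rigidly and the other classes stay fixed, until the chord touches a class. Call such a time a *contact*. Contacts are of two kinds.

- The time $t$ is a point of a class of $\omega$. From either side, the limit is the portrait obtained by copying that class's atom. It is the same for every point of the class.
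- The other end of the chord reaches an atom. Just afterwards, that end lies just past the last point of the atom's class. From either side, the limit adds $t$ to that class.

So each contact defines one *merged configuration*, in which we give the merged class the height of the atom involved. Call the interval between consecutive contacts a *sector*. Since faces have length one, sectors have length at most one. Each of $X,X'$ is either a merged configuration or a configuration $\omega+t$ with $t$ in a sector.

**A route from $I_j$ to $I_l$.** If $l\le j+1$, the route is $I_j\cup I_l$. Otherwise, $(j,l)$ is an edge of $T'$ and is not the longest upward edge from $j$. So $l$ is the first integer time after $j$ at which $Z_\omega$ equals some level $z\ge Z_\omega(j)$.

The last time before $l$ at which $Z_\omega$ jumps across $z$ is then an atom in $I_j$. Its class bounds the face of $\omega$ that contains $l$. Add to the route the boundary arcs of this face, from that class up to $l$. Along these arcs, $z\le Z_\omega\le z+1$. All points of one class give the same merged configuration. Hence the sectors that meet the route connect $X$ to $X'$ through merged configurations.

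**Locality.** Let $Z$ be the path of $\omega$ or of some $\omega+t$. At integer times it is within one of the path of $T$. Suppose that $t_1<t_2$ and that, for some level $y$,
$$Z(t_1-),\,Z(t_2-)\le y+O(1),\qquad Z\ge y-O(1)\ \text{ on }[t_1,t_2).\tag{4}$$
Then $\lfloor t_1\rfloor$ and $\lfloor t_2\rfloor$ are at distance $O(1)$ in $T$. Indeed, by the description of the edges in Section C.2, both are joined by $O(1)$ edges to the first later vertex at a suitable level $\max(0,y-O(1))$.

Condition (4) links $l$ to the atom in $I_j$ just found, and to the added arcs of the route. It links times close to $0$ with times close to $d'$. It also holds for the atoms of any two classes on a common face, since a face occupies a band of levels $[y,y+1]$.

So for large enough $L$, all of the following are near: the sectors meeting the route, the classes touched at their ends, and every class that shares a face with a resulting merged class. A contact has the angle of the class touched. Hence the route meets $R^{O(1)}$ sectors, each of length at least $\delta$.

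**Crossing one sector.** Let $J$ be one of these sectors. Set to zero the heights of the chord and of the classes touched at the two ends of $J$. At either end, or at $X$ or $X'$, this takes at most three height switches, each costing some $\sqrt{\mathcal D_i}$.

Now regard $a$ as a function of the chord's coordinate $w=h+2\pi\mathrm it$. It is holomorphic on the rectangle $|h|<1$, $t\in J$.

Let $w_0$ be an end of $J$, where the chord touches a class of multiplicity $k$. Continue $a$ analytically over $0<|w-w_0|<\delta$. By the choice of $\delta$, the chord meets no other class. Passing the angle of $w_0$ preserves the product of the two monodromies. So every portrait that occurs is one of the $2(k+2)$ splittings of the merged class, of which $k+2$ lie on each side of that angle.

Thus $a$ is a bounded holomorphic function of $(w-w_0)^{1/q}$, for some $q\le k+2$. Its value at the center is that of the merged configuration. Let $U_J$ consist of the rectangle and these two branched discs, and put $\mathcal I_J=\int_{U_J}|\partial a/\partial w|^2$.

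Expanding in a power series and using Cauchy–Schwarz gives $|a(w)-a(w_0)|^2\lesssim q\,\mathcal I_J$ for $|w-w_0|\le\delta/2$. On the rest of $J$, the mean value inequality gives $|\partial a/\partial t|\lesssim\sqrt{\mathcal I_J}/\operatorname{dist}(t,\partial J)$. So the oscillation of $a$ on the closed sector is
$$\lesssim\sqrt{R\,\mathcal I_J}\,\log(2/\delta).$$

Let $S$ be the sum of the integrals $\mathcal I_J$ and of the terms $\mathcal D_i$ used for height switches. Terms at configurations $\omega+t$ are integrated over $t\in I_j\cup I_l$ and summed over the new height. The first claim of the lemma now follows by Cauchy–Schwarz.

**Congestion.** Each term of $\int S\,d\mu$ integrates $|\partial a/\partial w_i|^2$ over some configurations with a distinguished class $i$. The constructions above preserve angles and change one multiplicity by at most one. So the measure is within a constant factor of the one in Lemma 13. It remains to count how often each point is used.

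From such a point, we recover its use by the following choices.

1. Choose the class containing the added point. It is $i$ or shares a face with $i$.
2. For a point in a branched disc, choose the direction in which the chord turns to reach the contact.
3. For a contact, choose a splitting of the merged class, which gives the sector.
4. Choose the original heights of at most three classes. Now $\omega$ is known.
5. Choose $j$ and $l$.

By locality, the number of options at each stage is at most $R^{O(1)}$, for the value $R$ of *every* instance that can result. For the last stage, note that the conditions (4) linking $j$ and $l$ to the sector involve only $Z_\omega$.

For a large constant $p$, the weight $R^{-p}$ of a use is therefore at most the probability of reaching it by uniformly random choices. So these weights sum to at most one. Lemma 13 gives the second claim. ∎

*Proof of Lemma 6.* By Lemma 15 and Cauchy–Schwarz over $\omega$,
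$$|f(T)-f(T')|^2\le R^{O(1)}\,\mathbb E\log^2(2/\delta)\;\mathbb ES\le R^{O(1)}\,\mathbb ES .$$
Since $R\le R_L(Q)$, this gives the weighted bound in Lemma 6, after increasing $p$.

Vertex degrees in a uniform triangulation have exponential tails [7]. So outside an event of probability $O(N^{-8})$, all degrees are at most $\log^2N$ and $\delta\ge N^{-10}$. As $a$ is bounded, we get $\mathcal E(f)\le(\log N)^{O(1)}/N$.

It remains to bound the variance. In an urn with $r$ points, resample each point from its conditional law at rate one. Under the natural coupling, a disagreement disappears at rate one and is copied at total rate at most $(r-1)/r$. So the expected Hamming distance contracts at rate $1/r$, and the spectral gap is at least $1/r$.

Tensorize over the intervals, and apply Lemma 15 with $l=j$. This gives
$$\mathbb E\operatorname{Var}(a\mid T)\le\frac1{|\Omega_N|}\sum_{(\xi,j,j)}(\xi_j+1)^2\,\mathbb E|a(X)-a(X')|^2\le\frac{(\log N)^{O(1)}}N .$$
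With $\mathbb Ea=0$ and Lemma 14, we get $\operatorname{Var}f\gtrsim1$. The real or imaginary part of $f$ has all three required properties. ∎

## D Removing the weights

In this section we prove Lemma 7. The main step is to show that the walk leaves states with a high degree quickly.

### D.1 A Hardy inequality for degrees

**Lemma 16.** *Root the dual tree at a side of a polygon with at least three sides. Let $E$ be the event that the left child of the top node is a leaf. For every real $F$,*
$$\|F\|^2\lesssim\mathcal E(F)+\mathbb E[F^2;E].$$

*Proof.* Suppose that $\|F\|=1$ and that both terms on the right are at most $\varepsilon^2$. We derive a contradiction for a small absolute constant $\varepsilon$.

Put $\nu=F^2\pi$. Address nodes by binary words, and let
$$m_k=2^{-k}\sum_{|x|=k}\nu(x\text{ is internal}).$$
A *pattern* is a nonempty finite prefix-closed set $S$ of words. It *occurs at $x$* if all nodes of $xS$ are internal.

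Two patterns of size $s$ are connected by at most $2s$ tree rotations, each of which is a bijection between the corresponding events. Let $\mathcal E_y$ be the part of $\mathcal E(F)$ coming from tree rotations at address $y$. Such a rotation changes the $\nu$-probability by $O(\sqrt{\mathcal E_y})$. Compare $S$ with a uniformly random path of $s$ nodes, and use Cauchy–Schwarz over $x$. This gives
$$2^{-k}\sum_{|x|=k}\nu(S\text{ occurs at }x)=m_{k+s-1}+O(s2^{-k/2}\varepsilon).\tag{5}$$

Apply (5) at the top node to a rightward path, with and without the top node's left child. The two probabilities differ by at most $\nu(E)$. It follows that $m_j\ge1-O(j^2\varepsilon)$. On the other hand, $m_j=0$ for large $j$, because the tree is finite.

Choose $k$ to maximize $m_k\,1.01^ke^{-\sqrt k}$. Then $m_k\ge1.01^{-k}$, and $k\to\infty$ as $\varepsilon\to0$. Let $h=\lfloor k/2\rfloor$, and let $x$ be a uniform word of length $k-h$. Let $Y$ be the fraction of its extensions to length $k$ that are internal.

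Two random extensions agree for exactly $i$ steps with probability at most $2^{-i}$. They then span a pattern of size $2h-i+1$. Since $Y=0$ unless $x$ is internal, Cauchy–Schwarz and (5) give
$$m_k^2=(\mathbb E_\nu Y)^2\le m_{k-h}\,\mathbb E_\nu Y^2\le\sum_{i=0}^h2^{-i}m_{k-h}m_{k+h-i}+O(k2^{-k/4}).$$
By the choice of $k$,
$$m_{k-h}m_{k+h-i}\le m_k^2\,1.01^i\exp\big(\sqrt{k-h}+\sqrt{k+h}-2\sqrt k\big).$$
The exponential tends to zero, and $k2^{-k/4}=o(m_k^2)$. So $m_k^2=o(m_k^2)$, a contradiction. ∎

**Lemma 17.** *Let $m(T)$ be the number of triangles at a fixed vertex $v$. For every real $F$,*
$$\mathbb E[mF^2]\lesssim\mathcal E(F)+\|F\|^2 .$$

*Proof.* The sides opposite $v$ in these triangles cut off $m$ sub-polygons. Let $m_0$ count those that are 2-gons. Let $m_1$ count the others in which the event of Lemma 16 holds. Applying Lemma 16 in each sub-polygon gives
$$\mathbb E[(m-m_0)F^2]\lesssim\mathcal E(F)+\mathbb E[m_1F^2].$$
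Flipping the root side of a sub-polygon counted by $m_1$ creates one counted by $m_0$. The new 2-gon determines the flip. Hence $\mathbb E[m_1F^2]\lesssim\mathcal E(F)+\mathbb E[m_0F^2]$.

Exactly $m-1$ flips lower $m$, and exactly $m-m_0$ flips raise it. By reversibility and Cauchy–Schwarz,
$$\mathbb E[(m_0-1)F^2]=\mathbb E\sum_{e\ni v}\big(F(T)^2-F(T^e)^2\big)\lesssim\sqrt{\mathcal E(F)\,\mathbb E[mF^2]} .$$
Combine the three bounds and absorb the square root. ∎

### D.2 Proof of Lemma 7

We use exponential weights, as in Davies's method for heat kernels [6]. Take $u$ real and put $\phi=\nabla\mathsf P_tu$.

A flip inside one of the four polygons surrounding the quadrilateral of $Q$ commutes with the flip $Q$. Therefore
$$\partial_t\phi=\Lambda\phi+\mathcal B\phi,$$
where $\Lambda$ generates the flips in these four polygons. The term $\mathcal B\phi(Q)$ is a signed sum of at most ten values $\phi(Q')$. Each such $Q'$ shares a triangulation with $Q$, and its quadrilateral overlaps that of $Q$. Let $\mathcal E_\Lambda$ be the Dirichlet form of $\Lambda$.

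Fix a vertex $v$. Let $\deg v$ be its degree in $Q$. Let $r(v)$ be the distance in the dual tree from the quadrilateral to the nearest cell containing $v$. For a small constant $\varepsilon$, a large constant $A$, and $0\le t\le t_0=1/A$, put
$$W=\exp\big(\varepsilon t\deg v-(1+At)\,r(v)\big).$$

Under $\Lambda$, there are $O(\deg v)$ flips that change $\deg v$ and $O(r(v)+1)$ flips that change $r(v)$. Each changes these quantities by at most one. Summing the identity
$$(W^2\phi-W'^2\phi')(\phi-\phi')=(W\phi-W'\phi')^2-(W-W')^2\phi\phi'$$
over these flips and all the other flips of $\Lambda$ gives
$$\langle W^2\phi\,\Lambda\phi\rangle\le-\mathcal E_\Lambda(W\phi)+O(1)\,\big\langle(\varepsilon^2\deg v+r(v)+1)W^2\phi^2\big\rangle .$$
The weights of $Q$ and $Q'$ are comparable in each term of $\mathcal B$. So $\langle W^2\phi\,\mathcal B\phi\rangle\lesssim\langle W^2\phi^2\rangle$. The implied constants do not depend on $\varepsilon\le1$ or $A\ge1$. Hence
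$$\frac12\frac{d}{dt}\langle W^2\phi^2\rangle\le-\mathcal E_\Lambda(W\phi)+\Big\langle\Big((\varepsilon+O(\varepsilon^2))\deg v-(A-O(1))\,r(v)+O(1)\Big)W^2\phi^2\Big\rangle .$$

Lemma 17, applied in the at most two surrounding polygons that contain $v$, gives
$$\langle\deg v\cdot W^2\phi^2\rangle\lesssim\mathcal E_\Lambda(W\phi)+\langle W^2\phi^2\rangle .$$
For small $\varepsilon$ and large $A$, we conclude that $\frac d{dt}\langle W^2\phi^2\rangle\lesssim\langle W^2\phi^2\rangle$.

Integrate up to $t_0$ and sum over $v$. At most $4\cdot2^r$ vertices have $r(v)=r$, so $\sum_ve^{-2r(v)}\lesssim1$. We obtain
$$\big\langle e^{2\varepsilon t_0R_*}|\nabla\mathsf P_{t_0}u|^2\big\rangle\lesssim\mathcal E(u),\qquad\text{where }R_*=\max_v\Big(\deg v-\frac{2r(v)}{\varepsilon t_0}\Big)\ge2 .$$

If $v'$ is adjacent to $v$, then $r(v')\le r(v)+\deg v$. By induction on graph distance, every vertex within distance $L$ of the quadrilateral has both $r(v)$ and $\deg v$ at most $O_L(R_*)$. Hence $R_L\lesssim_LR_*^L$, and so $R_L^p\lesssim_{L,p}e^{2\varepsilon t_0R_*}$. ∎

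## References

1. D. Aldous. The continuum random tree III. *Ann. Probab.* 21, 1993.
2. D. Aldous. Triangulating the circle, at random. *Amer. Math. Monthly* 101, 1994.
3. V. L. Alev, D. Frishberg, M. Sarantis, and P. Tetali. Faster mixing for triangulations via transport flows. arXiv:2605.02067. Conference version in ICALP 2026.
4. D. Blackwell and J. B. MacQueen. Ferguson distributions via Pólya urn schemes. *Ann. Statist.* 1, 1973.
5. P. Caputo. On the spectral gap of the Kac walk and other binary collision processes. *ALEA* 4, 2008.
6. E. B. Davies. *Heat Kernels and Spectral Theory.* Cambridge University Press, 1989.
7. L. Devroye, P. Flajolet, F. Hurtado, M. Noy, and W. Steiger. Properties of random triangulations and trees. *Discrete Comput. Geom.* 22, 1999.
8. D. Eppstein and D. Frishberg. Improved mixing for the convex polygon triangulation flip walk. ICALP 2023. arXiv:2207.09972.
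9. S. K. Lando and A. K. Zvonkin. *Graphs on Surfaces and Their Applications.* Springer, 2004.
10. J.-F. Le Gall. The uniform random tree in a Brownian excursion. *Probab. Theory Related Fields* 96, 1993.
11. D. A. Levin and Y. Peres. *Markov Chains and Mixing Times,* second edition. AMS, 2017.
12. L. McShine and P. Tetali. On the mixing time of the triangulation walk and other Catalan structures. In *Randomization Methods in Algorithm Design,* DIMACS Series 43.
13. M. Molloy, B. Reed, and W. Steiger. On the mixing rate of the triangulation walk. In *Randomization Methods in Algorithm Design,* DIMACS Series 43.
14. R. I. Oliveira. On the convergence to equilibrium of Kac's random walk on matrices. *Ann. Appl. Probab.* 19, 2009.
15. O. S. Rothaus. Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities. *J. Funct. Anal.* 64, 1985.
16. R. P. Stanley. Parking functions and noncrossing partitions. *Electron. J. Combin.* 4(2), 1997.
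17. W. P. Thurston, H. Baik, Y. Gao, J. H. Hubbard, Tan Lei, K. A. Lindsey, and D. P. Thurston. Degree-$d$-invariant laminations. arXiv:1906.05324.
18. S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. *Ann. Inst. H. Poincaré Probab. Statist.* 31, 1995.
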